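# Hölder continuity of the gradient of $(s,p)$-harmonic functions for all $1<p<2$ and $0<s<1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that local weak solutions of $(-\Delta_p)^su=0$ are $C^{1,\alpha}$ for every $p\in(1,2)$ and every $s\in(0,1)$. Only the natural tail condition is assumed, and the estimate is uniform as $s\uparrow1$. We also improve the known fractional differentiability of $\nabla u$. Away from critical points, solutions are $C^{1,\beta}$ for every $\beta<\min\{1,sp\}$, and the threshold $sp$ is sharp when $sp<1$.

## 1. Introduction

Let $N\ge2$, $1<p<2$, $0<s<1$ and $J(t)=|t|^{p-2}t$. A function $u\in W^{s,p}_{\rm loc}(\Omega)$ with $\int_{\mathbb R^N}|u|^{p-1}(1+|x|)^{-N-sp}dx<\infty$ is *$(s,p)$-harmonic* in $\Omega$ if
$$
\iint_{\mathbb R^N\times\mathbb R^N}\frac{J(u(x)-u(y))\,(\varphi(x)-\varphi(y))}{|x-y|^{N+sp}}\,dx\,dy=0
$$
for all $\varphi\in W^{s,p}(\mathbb R^N)$ with compact support in $\Omega$. Such functions are locally bounded [7]. Put
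$$
\mathfrak T(u;x_0,R)=\|u\|_{L^\infty(B_R(x_0))}+\Big(R^{sp}\int_{\mathbb R^N\setminus B_R(x_0)}\frac{|u(y)|^{p-1}}{|y-x_0|^{N+sp}}\,dy\Big)^{\frac1{p-1}} .
$$

### Previous results

- Bögelein, Duzaar, Liao, Molica Bisci and Servadei [1] proved, for $1<p\le2$ and all $s$, that $\nabla u\in L^q_{\rm loc}$ for every $q<\infty$, with constants stable as $s\uparrow1$. They also proved
$$
\nabla u\in W^{\gamma,q}_{\rm loc}\quad\text{for } q\ge2,\quad \gamma<\max\Big\{\frac{sp}q,\frac{1-(1-s)p}{q-1}\Big\}.\tag{1.1}
$$
Diening, Kim, Lee and Nowak [2] independently obtained higher differentiability in the $L^p$ scale.
- Biswas and Topp [3] proved local Lipschitz continuity when $sp>p-1$. Biswas and Sen [4] extended this to $sp>p-2$, which covers all $p\le 2$.
- Giovagnoli, Jesus and Silvestre [5] proved $C^{1,\alpha}$ regularity for $2\le p<2/(1-s)$, with constants that do not stay bounded as $s\uparrow1$. They left the case $p<2$ open.
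- Zhang [6] proved $C^{1,\alpha}$ regularity for $1<p<2$ under two further assumptions: $sp>p-1$ and $u\in L^\infty(\mathbb R^N)$. The exponent and the constant depend on $N,p,s$.

To my knowledge, [6] is the strongest result for $p<2$, and even the continuity of $\nabla u$ was open for $sp\le p-1$.

### New results

**Theorem 1.** *Let $N\ge 2$, $1<p<2$ and $0<s_0<1$. There are $\alpha\in(0,1)$ and $C$, depending only on $N,p,s_0$, with the following property. If $s\in[s_0,1)$, $u$ is $(s,p)$-harmonic in $\Omega$ and $B_{4R}(x_0)\Subset\Omega$, then $u\in C^{1,\alpha}(B_R(x_0))$ and*
$$
\|\nabla u\|_{L^\infty(B_R(x_0))}+R^{\alpha}[\nabla u]_{C^{0,\alpha}(B_R(x_0))}\le \frac CR\,\mathfrak T(u;x_0,4R).
$$

This removes both extra assumptions of [6] and adds uniformity as $s\uparrow1$. Together with [5], it gives $C^{1,\alpha}$ regularity for all $p>1$ and $s\in(0,1)$ with $sp>p-2$.

Throughout the paper,
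$$
\sigma=1-\tfrac p2(1-s),\qquad\text{so that}\qquad 2\sigma=sp+2-p,\quad s<\sigma<1,\quad sp<2\sigma<sp+1 .
$$

**Theorem 2.** *In the setting of Theorem 1, $\nabla u\in W^{2\sigma/q,\,q}_{\rm loc}(\Omega)$ for every $q\in[2,\infty)$, and*
$$
(1-s)\,[\nabla u]^q_{W^{2\sigma/q,q}(B_R(x_0))}\le C^qR^{N-2\sigma-q}\,\mathfrak T(u;x_0,4R)^q .
$$

The order $2\sigma/q$ is strictly larger than both numbers in (1.1). Indeed $2\sigma>sp$, and $\frac{2\sigma}q>\frac{2\sigma-1}{q-1}$ because $q>2\sigma$.

**Theorem 3.** *Let $1<p<2$ and $0<s<1$.*

*(a) If $u$ is $(s,p)$-harmonic in $\Omega$, then $u\in C^{1,\beta}_{\rm loc}(\Omega\cap\{\nabla u\ne0\})$ for all $0<\beta<\min\{1,sp\}$.*

*(b) If $sp<1$, there is a bounded function that is $(s,p)$-harmonic and nonconstant in $B_1$ and that, for every $\gamma>sp$, fails to be $C^{1,\gamma}$ on every nonempty open subset of $B_1\cap\{\nabla u\neq0\}$.*

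By (b), the exponent in Theorem 1 must degenerate as $s_0\downarrow0$. We do not determine the optimal exponent at critical points.

### Method

The linearized kernel $|u(x)-u(y)|^{p-2}|x-y|^{-N-sp}$ has no useful upper bound when $p<2$, which obstructs the usual cut-off arguments. We therefore put the cut-off in the *direction of differentiation*: we compare $u$ with $u(x+tX(x))$ for a compactly supported vector field $X$. The error terms then contain only positive powers of the increments of $u$. A suitable choice of $X$ gives level-set inequalities for $\partial_eu$ that use only the lower bound on the kernel.

They lead to a dichotomy: either $\sup|\nabla u|$ drops on a smaller ball, or $u$ is close to a nonconstant linear function. In the second case we improve flatness. For $sp\le p-1$ the far field is not small, so we estimate its oscillation, using the cancellation in Lemma 2.1.

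Several ideas are borrowed.

- The dichotomy is classical for the $p$-Laplacian, see [10]. Its nonlocal use, with a tail of order $sp+1$, is from [5].
- Comparison by domain variations was used for nonlocal energies by Savin and Valdinoci [11].
- The compactness scheme follows Caffarelli, Roquejoffre and Savin [12]. Linearization at affine functions for $p<2$ is also used in [6].
- Wiener's argument was applied to Liouville theorems for Fourier multipliers in [13].
- The level-set arguments go back to De Giorgi, Moser and Stampacchia.

None of the regularity theorems of [1]–[6] is used in the proofs.

## 2. Preliminaries

We assume $s\in[s_0,1)$. Constants depend only on $N,p,s_0$ unless indicated otherwise. Write
$$
\delta f(x,y)=f(x)-f(y),\quad k(z)=(1-s)|z|^{-N-sp},\quad d\mu=k(x-y)\,dx\,dy,\quad \kappa=\frac{s_0}{2N},
$$
$$
\mathcal P_B(f)=\iint_{B\times B}|\delta f|^p\,d\mu,\qquad \mathcal D_B(f,g)=\iint_{B\times B}|x-y|^{p-2}\,\delta f\,\delta g\,d\mu .
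$$
Thus $\mathcal D_B(f):=\mathcal D_B(f,f)=(1-s)[f]^2_{W^{\sigma,2}(B)}$. Fix a radial $\zeta\in C_c^\infty(B_1;[0,1])$ with $\zeta=1$ on $B_{1/2}$, and let $\zeta_\rho=\zeta(\cdot/\rho)$.

For $0<\nu\le1$, polar coordinates give
$$
\int_{B_r}|z|^pk\,dz\le Cr^{p(1-s)},\qquad \int_{B_r\cap\{|z_1|\le\nu|z|\}}|z_1|^{p-2}|z|^2k\,dz\le C\nu^{p-1}r^{p(1-s)}.\tag{2.1}
$$
We use the standard inequalities
$$
(p-1)(|a|+|b|)^{p-2}\le\frac{J(a)-J(b)}{a-b}\le2(|a|+|b|)^{p-2},\tag{2.2}
$$
$$
|J(a+b)-J(a)|\le2\min\{|b|^{p-1},|a|^{p-2}|b|\},\tag{2.3}
$$
$$
|J(a+b)-J(a)-(p-1)|a|^{p-2}b|\le C|a|^{p-3}b^2 .\tag{2.4}
$$
Here (2.3) follows from (2.2). Inequality (2.4) follows from Taylor's formula if $|b|\le|a|/2$, and from (2.3) otherwise. We also use
$$
\delta(\eta^2f)=\tfrac12\big(\eta(x)^2+\eta(y)^2\big)\delta f+\tfrac12\big(f(x)+f(y)\big)\delta(\eta^2).\tag{2.5}
$$

**Lemma 2.1.** *For $c\in\mathbb R$ and $E>0$,*
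$$
\int_{\mathbb R}\sup_{|b|\le E}\big|J(t+b+c)-J(t+c)-J(t+b)+J(t)\big|\,dt\le C|c|^{p-1}E .
$$

*Proof.* Let $m=\max\{|c|,E\}$. For $|t|\ge4m$ the integrand is at most $C|c|E|t|^{p-3}$. This contributes at most $C|c|Em^{p-2}\le C|c|^{p-1}E$.

For $|t|<4m$ use (2.3). If $m=E$, bound the integrand by $4|c|^{p-1}$. If $m=|c|$, bound it by $2E(|t+c|^{p-2}+|t|^{p-2})$. Both bounds integrate to at most $C|c|^{p-1}E$. ∎

The next lemma is a weak form of the Bourgain–Brezis–Mironescu inequalities [9].

**Lemma 2.2.** *Let $B$ be a ball. With constants that also depend on its radius,*
$$
[f]^p_{W^{s_0/2,p}(B)}\le C\mathcal P_B(f),\qquad[f]^2_{W^{s_0/2,2}(B)}\le C\mathcal D_B(f).\tag{2.6}
$$
*If $A=B\cap\{f\ne0\}$ and $|B\setminus A|\ge\nu|B|$, then*
$$
\|f\|^2_{L^2(B)}\le C\nu^{-1}\mathcal D_B(f),\tag{2.7}
$$
$$
\|f\|_{L^1(B)}\le C_\nu|A|^{1-\frac1p+\kappa}\,\mathcal P_B(f)^{\frac1p},\qquad \|f\|_{L^1(B)}\le C_\nu|A|^{\frac12+\kappa}\,\mathcal D_B(f)^{\frac12}.\tag{2.8}
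$$

*Proof.* Scale so that $\operatorname{diam}B=1$. Let $(\gamma,q)$ be $(s,p)$ or $(\sigma,2)$, and set
$$
I(h)=\int_{B\cap(B-h)}|f(x+h)-f(x)|^qdx,\qquad a_j=\int_{2^{-j-1}<|h|\le2^{-j}}\frac{I(h)}{|h|^{N+q}}\,dh .
$$
Since $B$ is convex, $I(2h)\le2^qI(h)$, so $a_j\le a_{j+1}$. The quantity $[f]^q_{W^{\gamma,q}(B)}$ is comparable to $\sum_{j\ge0}a_j2^{-j(1-\gamma)q}$, with absolute constants. Summing over $j\ge i$ gives
$$
a_i\le C(1-\gamma)2^{i(1-\gamma)q}[f]^q_{W^{\gamma,q}(B)}.
$$
Multiply by $2^{-i(1-s_0/2)q}$ and sum over $i$. Since $\gamma\ge s_0$ and $1-\gamma\le1-s$, this proves (2.6).

Next,
$$
|B\setminus A|\int_B|f|^q\le\iint_{B\times B}|\delta f|^q\,dx\,dy\le C[f]^q_{W^{s_0/2,q}(B)} .
$$
This gives (2.7). Combined with Hölder's inequality and the embedding $W^{s_0/2,q}(B)\subset L^{q^*}(B)$, where $1/q^*=1/q-\kappa$ (see [8]), it gives (2.8). ∎

**Lemma 2.3.** *Let $w\in L^1(B)$ and $A_l=B\cap\{w>l\}$. Suppose that $\int_B(w-l)_+\le M|A_l|^{1+\gamma}$ for all $l\ge l_0$.*

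*(i) If $\gamma>0$, then $w\le l_0+(1+\frac1\gamma)M|A_{l_0}|^\gamma$ a.e.*

*(ii) If $-1<\gamma<0$ and $l_0=0$, then $|A_l|\le C_\gamma(M/l)^{1/|\gamma|}$ for all $l>0$.*

*Proof.* The function $F(l)=\int_B(w-l)_+$ satisfies $-F'=|A_l|\ge(F/M)^{1/(1+\gamma)}$ a.e. As long as $F>0$, this says
$$
-\tfrac{1+\gamma}{\gamma}\big(F^{\gamma/(1+\gamma)}\big)'\ge M^{-1/(1+\gamma)} .
$$
For $\gamma>0$, integrate and use $F(l_0)\le M|A_{l_0}|^{1+\gamma}$ to get (i). For $\gamma<0$, integration gives $F(l)\le C_\gamma\, l\,(M/l)^{1/|\gamma|}$, and (ii) follows from $|A_{2l}|\le F(l)/l$. ∎

## 3. Inner variations

Let $u$ be $(s,p)$-harmonic in $\Omega$ and let $X\in C_c^\infty(\Omega;\mathbb R^N)$. For small $t>0$, the map $\Phi_t=\mathrm{id}+tX$ is a diffeomorphism of $\mathbb R^N$, and both $\Phi_t$ and $\Phi_t^{-1}$ are $2$-Lipschitz. It maps every set containing $\operatorname{supp}X$ onto itself. Put
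$$
u_t=u\circ\Phi_t,\qquad w_t=\frac{u_t-u}t,\qquad U_t=|\delta u|+|\delta u_t|,
$$
$$
b_t(x,y)=|\operatorname{div}X(x)|+|\operatorname{div}X(y)|+\frac{|X(x)-X(y)|}{|x-y|}+C_Xt,
$$
where $C_X$ is a sufficiently large constant depending on $X$. Integrands containing $U_t^{p-2}$ are set to zero where $U_t=0$. Note that $\delta w_t=0$ there.

**Lemma 3.1.** *Let $l\ge0$, $\varphi=(w_t-l)_+$ and $A=\{w_t>l\}$. If $B$ is a ball with $A\Subset B\Subset\Omega$, then*
$$
\iint_{B\times B}U_t^{p-2}\,\delta w_t\,\delta\varphi\,d\mu\le C\iint_{A\times B}U_t^p\,b_t^2\,d\mu+C\iint_{A\times B^c}\varphi(x)\,|\delta u_t|^{p-1}b_t\,d\mu .
$$

*Proof.* Since $w_t$ vanishes outside $\operatorname{supp}X$, both $\varphi$ and $\varphi\circ\Phi_t^{-1}$ are admissible test functions. Testing with the second and changing variables gives $\iint J(\delta u_t)\,\delta\varphi\,m_t\,d\mu=0$, where
$$
m_t(x,y)=\det D\Phi_t(x)\,\det D\Phi_t(y)\,\Big(\frac{|x-y|}{|\Phi_t(x)-\Phi_t(y)|}\Big)^{N+sp}.
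$$
Since $\det D\Phi_t=1+t\operatorname{div}X+O(t^2)$, we have $|m_t-1|\le Ctb_t$. Subtracting the equation tested with $\varphi$ gives
$$
\iint\big(J(\delta u_t)-J(\delta u)\big)\delta\varphi\,d\mu=\iint J(\delta u_t)\,\delta\varphi\,(1-m_t)\,d\mu .
$$
Both integrals converge absolutely.

We have $\delta w_t\,\delta\varphi\ge|\delta\varphi|^2$. By (2.2), the left integrand is at least $(p-1)tU_t^{p-2}\delta w_t\,\delta\varphi\ge0$. On $B\times B$ the right integrand vanishes unless $x\in A$ or $y\in A$, and by Young's inequality it is at most
$$
\tfrac{p-1}2\,t\,U_t^{p-2}|\delta\varphi|^2+Ct\,U_t^pb_t^2 .
$$
Absorb the first term, use the symmetry in $x$ and $y$, and divide by $t$. ∎

Lipschitz continuity is known [3, 4]. We need it with constants uniform in $s$, so we derive it from Lemma 3.1.

**Proposition 3.2.** *If $u$ is $(s,p)$-harmonic in $B_4$ and $\mathfrak T(u;0,4)\le1$, then $\|\nabla u\|_{L^\infty(B_2)}\le C$, and $\mathcal D_{B_1}(\partial_eu)\le C$ for every unit vector $e$.*

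*Proof.* For $2\le r\le3$ put $g_r(x)=\big(\int_{B_r}|\delta u(x,y)|^pk(x-y)\,dy\big)^{1/p}$. Minkowski's inequality and (2.1) give
$$
\|g_r\|_{L^q(B_r)}\le C\|\nabla u\|_{L^q(B_r)}\qquad\text{if } q\ge p \text{ and } u\in W^{1,q}(B_r).\tag{3.1}
$$

*Step 1: the Caccioppoli estimate.* Test the equation with $\eta^2u$, where $\eta\in C_c^\infty(B_{7/2};[0,1])$ equals $1$ on $B_3$. Pairs with one point outside $B_4$ contribute at most $C$. On $B_4\times B_4$ use (2.5), the bound
$$
|\delta(\eta^2)|\le C\big(\eta(x)^2+\eta(y)^2\big)^{(p-1)/p}|x-y|,
$$
Young's inequality and (2.1). This gives $\|g_3\|_{L^p(B_3)}\le C$.

*Step 2: gain of integrability.* Let $2\le r'<r\le3$ and $p\le q<\infty$, and suppose $\|g_r\|_{L^q(B_r)}\le C$. In this step constants may depend on $q$ and $r-r'$. Apply Lemma 3.1 with $B=B_r$ and $X=\chi e$, where $\chi\in C_c^\infty(B_{(r+r')/2})$ equals $1$ on $B_{r'}$. Then $b_t\le C$ for small $t$.

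A change of variables gives $\int_BU_t^p\,k(x-y)\,dy\le C\big(g_r(x)^p+g_r(\Phi_t(x))^p\big)$. Put $d=|A|^{1/p-1/q}$. By Hölder's inequality and Lemma 3.1,
$$
\iint_{A\times B}U_t^p\,d\mu\le Cd^p,\qquad \iint_{B\times B}U_t^{p-2}|\delta\varphi|^2d\mu\le C\big(d^p+\|\varphi\|_{L^1}\big).
$$
Let $Y=\mathcal P_B(\varphi)^{1/p}$, which is finite. Write $|\delta\varphi|^p=(U_t^{p-2}|\delta\varphi|^2)^{p/2}(U_t^p)^{1-p/2}$. Hölder's inequality on the set where $\delta\varphi\ne0$ yields
$$
Y^2\le Cd^{2-p}\big(d^p+\|\varphi\|_{L^1}\big).
$$
By (2.8), $\|\varphi\|_{L^1}\le C|A|^{1-1/p+\kappa}Y\le Cd^{p-1}Y$. Hence $Y^2\le Cd^2+CdY$, so $Y\le Cd$. Therefore
$$
\int(w_t-l)_+\le C\,|\{w_t>l\}|^{1+\kappa-1/q}\qquad\text{for all } l\ge0 .
$$
The same holds for $-w_t$, by applying the argument to $-u$. On $B_{r'}$, $w_t$ is the ordinary difference quotient of $u$ in the direction $e$.

If $1/q<\kappa$, Lemma 2.3(i) gives $\|\nabla u\|_{L^\infty(B_{r'})}\le C$. If $1/q\ge\kappa$, we may lower the exponent and apply Lemma 2.3(ii) with $\gamma=\frac23\kappa-\frac1q$. This gives
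$$
\|\nabla u\|_{L^{\tilde q}(B_{r'})}\le C,\qquad \frac1{\tilde q}=\frac1q-\frac\kappa2 .
$$
By (3.1) the step can then be repeated. Starting from $q=p$ and $r=3$, at most $2/\kappa+1$ steps give $\|\nabla u\|_{L^\infty(B_2)}\le C$.

*Step 3.* Apply Lemma 3.1 to $\pm u$ with $B=B_2$, $X=\zeta_2e$ and $l=0$. Now $|w_t|\le C$, and $U_t\le C|x-y|$ on $B\times B$. Since $p<2$, we obtain $\mathcal D_{B_2}((\pm w_t)_+)\le C$. As $w_t\to\partial_eu$ a.e. in $B_1$, Fatou's lemma completes the proof. ∎

**Proof of Theorem 2.** By scaling and homogeneity, assume $x_0=0$, $R=1$ and $\mathfrak T(u;0,4)=1$. Combine Proposition 3.2 with the bound $|\delta\nabla u|^q\le(2\|\nabla u\|_{L^\infty(B_1)})^{q-2}|\delta\nabla u|^2$ on $B_1\times B_1$. ∎

## 4. Either the gradient drops or the solution is flat

Define
$$
S_ru(x)=\frac{u(rx)}r,\qquad T(u)=\int_{|y|>1}\frac{|u(y)|^{p-1}}{|y|^{N+sp+1}}\,dy,\qquad T_0=\frac{2|\mathbb S^{N-1}|}{s_0}.
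$$
Let $\mathcal S_s$ be the class of functions $u$ that are $(s,p)$-harmonic and $1$-Lipschitz in $B_1$ and satisfy $u(0)=0$ and $T(u)\le T_0$.

If $|u(y)|\le|y|$ in $B_1$ and $0<r\le1$, then
$$
T(S_ru)=r^{2\sigma}\int_{|y|>r}\frac{|u|^{p-1}}{|y|^{N+sp+1}}\,dy\le r^{2\sigma}T(u)+\frac{T_0}4(1-r^{2\sigma}).\tag{4.1}
$$
So $S_r$ maps $\mathcal S_s$ to itself. In particular, if $u=S_{1/R}\bar u$ with $\bar u\in\mathcal S_s$, then
$$
\int_{|y|>\tau}\frac{|u|^{p-1}}{|y|^{N+sp+1}}\,dy\le T_0\,\tau^{-2\sigma}\qquad(0<\tau\le R).\tag{4.2}
$$

**Lemma 4.1.** *For each $\nu\in(0,\frac12)$ there are $\lambda,\theta\in(0,\frac12)$, depending only on $N,p,s_0,\nu$, with $\lambda^{2s_0}\le\frac14$ and the following property. If $\bar u\in\mathcal S_s$, $|e|=1$ and*
$$
|\{\partial_e\bar u\le1-\nu\}\cap B_{2\lambda}|\ge\nu|B_{2\lambda}|,\tag{4.3}
$$
*then $\partial_e\bar u\le1-\theta$ a.e. in $B_\lambda$.*

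*Proof.* Let $R=1/\lambda\ge16$, $u=S_\lambda\bar u$ and $v=\partial_eu$. Then $u$ is $(s,p)$-harmonic and $1$-Lipschitz in $B_R$. After a rotation, $e=e_1$. Define
$$
Z_1=\big(\partial_2(x_2\zeta_2),\,-\partial_1(x_2\zeta_2),\,0,\dots,0\big),\qquad Z_2=Z_1(\cdot/2),\qquad\Lambda=\|Z_1\|_\infty\ge1 .
$$
For $i=1,2$, the field $Z_i$ is divergence free, equals $e$ on $B_i$, and is supported in $B_{2i}$.

*Step 1: a level-set inequality.* For $\lambda^{2s_0}\le\vartheta\le\frac12$ and $i\in\{1,2\}$, put
$$
X=(1-\vartheta)\zeta_R\,e+\vartheta Z_i,\qquad w=X\cdot\nabla u .
$$
Note that $w=v$ in $B_i$ and $\{w>1-\vartheta\}\subset B_{2i}$. We claim that
$$
\mathcal D_{B_8}\big(w,(w-l)_+\big)\le C\vartheta^2\,|\{w>l\}|\qquad\text{for all } l\ge1-\vartheta.\tag{4.4}
$$

Apply Lemma 3.1 with $B=B_8$. The Lipschitz bound gives $|w_t|\le|X|$. Hence $A\subset B_4$ and $0\le\varphi\le\Lambda\vartheta$. Also $U_t\le3|x-y|$ on $B\times B$. For $x\in B_4$ we have $\operatorname{div}X(x)=0$, and so
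$$
b_t(x,y)\le C_Xt+\begin{cases}C\vartheta,&|y|<8,\\ C|y|^{-1}\big(\vartheta+\mathbf 1_{\{|y|\ge R/2\}}\big),&|y|\ge8.\end{cases}
$$
Moreover $|\delta u_t(x,y)|\le C+|u(y)|$. By (4.2),
$$
\int_{|y|\ge 8}|\delta u_t|^{p-1}b_t\,k(x-y)\,dy\le C\vartheta+CR^{-2\sigma}+O(t).
$$
The $O(t)$ term depends on $u$ and $X$ but is uniform in $x\in B_4$. Since $R^{-2\sigma}\le\vartheta$, Lemma 3.1 and (2.1) give, for small $t$,
$$
\mathcal D_{B_8}\big(w_t,(w_t-l)_+\big)\le C\vartheta^2|\{w_t>l\}| .
$$
Use this at a level $l'>l$. As $w_t\to w$ a.e., we have $\limsup_{t\to0}|\{w_t>l'\}|\le|\{w>l\}|$. Fatou's lemma, first as $t\to0$ and then as $l'\downarrow l$, proves (4.4).

*Step 2: $v$ is close to $1$ only on a small set.* Let $n\in\mathbb N$ and $\vartheta_j=2^{-j}\nu$. Assume
$$
\lambda^{2s_0}\le\frac{\vartheta_n}{4\Lambda}.\tag{4.5}
$$
By (4.4) with $i=2$,
$$
\mathcal D_{B_2}\big(v,(v-1+\vartheta_j)_+\big)\le C\vartheta_j^2\qquad(1\le j\le n).
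$$
Set
$$
\Psi(t)=\sum_{j=1}^n\vartheta_j^{-1}(t-1+\vartheta_j)_+,\qquad\Theta(t)=\sum_{j=1}^n\vartheta_j^{-2}(t-1+\vartheta_j)_+ .
$$
Summing a geometric series shows $(\Psi')^2\le4\Theta'$. By Cauchy–Schwarz, $(\Psi(a)-\Psi(b))^2\le4(a-b)(\Theta(a)-\Theta(b))$. Therefore
$$
\mathcal D_{B_2}(\Psi(v))\le4\,\mathcal D_{B_2}(v,\Theta(v))\le Cn .
$$
By (4.3), $\Psi(v)$ vanishes on a subset of $B_2$ of measure at least $\nu|B_2|$. So (2.7) gives $\int_{B_2}\Psi(v)^2\le Cn/\nu$. Where $v>1-\vartheta_n/2$ we have $\Psi(v)\ge n/2$. Hence
$$
|\{v>1-\vartheta_n/2\}\cap B_2|\le\frac C{n\nu}.\tag{4.6}
$$

*Step 3: the pointwise bound.* Take $i=1$ and $\vartheta=\vartheta_n/(4\Lambda)$ in Step 1. If $w(x)>1-\vartheta$, then $x\in B_2$ and $v(x)>1-2\Lambda\vartheta=1-\vartheta_n/2$. By (4.4) and (2.8),
$$
\int(w-l)_+\le C\vartheta\,|\{w>l\}|^{1+\kappa}\qquad(l\ge1-\vartheta).
$$
Lemma 2.3(i) and (4.6) now give $w\le1-\vartheta+C\vartheta(n\nu)^{-\kappa}$.

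The constant $C$ does not depend on $n$ or $\lambda$. Choose $n$ with $C(n\nu)^{-\kappa}\le\frac12$, and then $\lambda\le\frac1{16}$ satisfying (4.5). Since $w=v$ in $B_1$, the lemma holds with $\theta=\vartheta/2$. ∎

**Proposition 4.2.** *For every $\epsilon>0$ there are $\lambda,\theta\in(0,\frac12)$, depending only on $N,p,s_0,\epsilon$, such that each $u\in\mathcal S_s$ satisfies at least one of the following:*

*(A) $(1-\theta)^{-1}S_\lambda u\in\mathcal S_s$;*

*(B) $|S_{2\lambda}u(x)-e\cdot x|\le\epsilon$ in $B_1$ for some unit vector $e$.*

*Proof.* Take $\lambda,\theta$ from Lemma 4.1, with $\nu$ to be chosen. Suppose $u$ satisfies (4.3) for every $e$. Then $|\nabla u|\le1-\theta$ a.e. in $B_\lambda$. By (4.1), $T(S_\lambda u)\le T_0/2$. Since $(1-\theta)^{1-p}\le2$, (A) holds.

Otherwise (4.3) fails for some $e$. The function $f=S_{2\lambda}u-e\cdot x$ is $2$-Lipschitz in $B_1$, and $f(0)=0$. From $|\nabla u-e|^2\le2(1-\partial_eu)$ we get $\int_{B_1}|\nabla f|^2\le6\nu|B_1|$. By the Arzelà–Ascoli theorem, this forces $\|f\|_{L^\infty(B_1)}\le\epsilon$ when $\nu=\nu(N,\epsilon)$ is small enough. ∎

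## 5. Flat solutions

### 5.1. Oscillation of the far field

For $\rho>0$ let
$$
F_\rho(x)=\int J(u(x)-u(y))\,[(1-\zeta_\rho)k](x-y)\,dy .
$$
The equation is equivalent to
$$
\iint J(\delta u)\,\delta\varphi\,\zeta_\rho(x-y)\,d\mu=-2\int F_\rho\,\varphi\,dx .\tag{5.1}
$$
Put $h_\tau=(\zeta_{2\tau}-\zeta_\tau)k$ and
$$
G_\tau(x)=F_\tau(x)-F_{2\tau}(x)=\int J(u(x)-u(y))\,h_\tau(x-y)\,dy .
$$
The kernel $h_\tau$ is even and supported in $\{\tau/2\le|z|<2\tau\}$. It satisfies $|h_\tau|+\tau|\nabla h_\tau|\le C\tau^{-N-sp}$.

**Lemma 5.1.** *Let $\ell(y)=a\cdot y$ with $\frac12\le|a|\le2$. Let $u$ be continuous in $B_{3\tau}$, with $u(0)=0$ and $|u-\ell|\le E$ there. If $|x|\le\tau$ and $|u(x)|\le2|x|$, then*
$$
|G_\tau(x)-G_\tau(0)|\le C\tau^{-1-sp}|x|^{p-1}E+C\tau^{-2\sigma}|u(x)-\ell(x)| .
$$

*Proof.* Let $Q=J(\delta u)-J(\delta\ell)$. Since $h_\tau$ is even and $J$ is odd, $G_\tau(x)=\int Q(x,y)h_\tau(x-y)\,dy$. Thus $G_\tau(x)-G_\tau(0)$ equals
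$$
\int_{B_{3\tau}} Q(0,y)\big(h_\tau(x-y)-h_\tau(-y)\big)dy+\int_{B_{3\tau}}\big(Q(x,y)-Q(0,y)\big)h_\tau(x-y)\,dy .
$$
By (2.3), $|Q(0,y)|\le2|\ell(y)|^{p-2}E$. So the first integral is bounded by $CE|x|\tau^{p-3-sp}\le CE|x|^{p-1}\tau^{-1-sp}$.

For the second, put $t=-\ell(y)$, $b=\ell(y)-u(y)$ and $c=u(x)$. Then
$$
Q(x,y)-Q(0,y)=\big[J(t+b+c)-J(t+c)-J(t+b)+J(t)\big]+\big[J(t+c)-J(t+\ell(x))\big].
$$
Apply Lemma 2.1 on lines parallel to $a$. The absolute value of the first bracket then has integral at most $C\tau^{N-1}|x|^{p-1}E$ over $B_{3\tau}$. By (2.3), the second bracket is bounded by $2|\ell(x-y)|^{p-2}|u(x)-\ell(x)|$, whose integral is at most $C\tau^{N+p-2}|u(x)-\ell(x)|$. Multiply both bounds by $C\tau^{-N-sp}$. ∎

### 5.2. A Liouville theorem

For $\varphi\in C_c^\infty(\mathbb R^N)$ and $s<1$ define
$$
L_{s,\rho}\varphi(x)=\int\big(2\varphi(x)-\varphi(x+z)-\varphi(x-z)\big)\,|z_1|^{p-2}\zeta_\rho(z)k(z)\,dz .
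$$
For $s=1$ set
$$
L_{1,\rho}\varphi(x)=-\frac1p\int_{\mathbb S^{N-1}}|\xi_1|^{p-2}\,D^2\varphi(x)\xi\cdot\xi\,d\xi .
$$
Fix $\rho$ and $\varphi$. By Taylor's formula and polar coordinates, $s\mapsto L_{s,\rho}\varphi$ is continuous on $(0,1]$ in the uniform norm. The supports of these functions lie in a fixed ball.

**Lemma 5.2.** *Let $s\in(0,1]$, $0<\beta<\min\{1,sp\}$, and let $\omega$ be measurable with $|\omega(x)|\le\Lambda(1+|x|)^{1+\beta}$. Suppose that*
$$
\lim_{m\to\infty}\int\omega\,L_{s,2^m}\varphi\,dx=0\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R^N)\text{ with }\textstyle\int\varphi=0 .
$$
*Then $\omega$ is affine.*

*Proof.* Let $\mathcal B$ be the convolution algebra $L^1\big((1+|x|)^{1+\beta}dx\big)$, and let $\int\varphi=0$. We first show that $L_{s,2^m}\varphi$ converges in $\mathcal B$. This is trivial for $s=1$.

For $s<1$, put $H_\tau(z)=|z_1|^{p-2}h_\tau(z)$. Then
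$$
L_{s,2\tau}\varphi-L_{s,\tau}\varphi=2\varphi\int H_\tau-2\varphi*H_\tau,\qquad \|H_\tau\|_{L^1}\le C\tau^{-2\sigma}.
$$
For $x\in\operatorname{supp}\varphi$ and large $\tau$,
$$
\|H_\tau(\cdot-x)-H_\tau\|_{L^1}\le C\tau^{-1-sp}\int_{\mathbb R}\big||t-x_1|^{p-2}-|t|^{p-2}\big|\,dt+C|x|\tau^{p-3-sp}\le C_\varphi\tau^{-1-sp}.
$$
Since $\varphi$ has mean zero and $\varphi*H_\tau$ is supported in $B_{3\tau}$, we get $\|\varphi*H_\tau\|_{\mathcal B}\le C_\varphi\tau^{\beta-sp}$. These bounds are summable over dyadic $\tau$, which proves convergence.

Call the limit $L\varphi$. Its Fourier transform is $\mathfrak m\,\hat\varphi$. For $s<1$,
$$
\mathfrak m(\xi)=2\int(1-\cos(\xi\cdot z))\,|z_1|^{p-2}k(z)\,dz,
$$
and for $s=1$, $\mathfrak m$ is a positive definite quadratic form. In both cases $\mathfrak m(\xi)>0$ for $\xi\ne0$. Applying the hypothesis to $\varphi(x-\cdot)$ gives $\omega*L\varphi=0$.

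Fix $\xi_0\ne0$. Choose a complex-valued $\varphi$ of mean zero such that $f=L\varphi$ satisfies $\hat f(\xi_0)=1$. Let $\psi_0$ be a Schwartz function with $\hat\psi_0=1$ near $0$. Put
$$
\psi(x)=e^{i\xi_0\cdot x}r^N\psi_0(rx),\qquad g=\psi-\psi*f\in\mathcal B .
$$
For small $r>0$,
$$
\|g\|_{L^1}\le\int|f(y)|\,\|\psi_0-\psi_0(\cdot-ry)\|_{L^1}\,dy\le\tfrac12 .
$$
Since $(1+|\sum_{i=1}^ny_i|)^{1+\beta}\le n\sum_{i=1}^n(1+|y_i|)^{1+\beta}$, the convolution powers satisfy
$$
\|g^{*n}\|_{\mathcal B}\le n^22^{1-n}\|g\|_{\mathcal B}\to0 .
$$
Let $\chi$ be a Schwartz function whose Fourier transform is supported in the neighbourhood of $\xi_0$ where $\hat\psi=1$. Then $\chi*g=\chi-\chi*f$. Since $\omega*f=0$,
$$
\omega*\chi=\omega*\chi*g=\dots=\omega*\chi*g^{*n}\to0 .
$$
So $\hat\omega$ vanishes near $\xi_0$. Hence $\hat\omega$ is supported at the origin and $\omega$ is a polynomial. By the growth bound, it is affine. ∎

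### 5.3. Improvement of flatness

In this subsection, fix $0<\beta<\min\{1,s_0p\}$. Constants may depend on $\beta$.

**Lemma 5.3.** *Let $s_j\in[s_0,1)$, let $R_j\to\infty$ be powers of $2$, and let $u_j=S_{1/R_j}\bar u_j$ with $\bar u_j\in\mathcal S_{s_j}$. Suppose that*
$$
u_j(x)=a_j\cdot x+R_j^{-\beta}\omega_j(x),\qquad\tfrac12\le|a_j|\le2,\qquad|\omega_j(x)|\le4(1+|x|)^{1+\beta}\ \text{ in }B_{R_j}.
$$
*Then a subsequence of $\omega_j$ converges uniformly in $B_1$ to a linear function.*

*Proof.* Since the orthogonal group is compact, we may rotate so that each $a_j$ is a positive multiple of $e_1$. We may also assume $s_j\to s_\infty\in[s_0,1]$. We often drop the index $j$, and write $\varepsilon=R^{-\beta}$, $\ell(x)=a\cdot x$ and $f_\rho=F_\rho/\varepsilon$. Below, $1\le M\le\rho$ are powers of $2$, and $j$ is so large that $R\ge16\rho$.

*Step 1: the far field.* We claim that
$$
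\sup_{B_M}|f_\rho-f_\rho(0)|\le C_M\,\rho^{\beta-s_0p}.\tag{5.2}
$$
Write $F_\rho=\sum_{\rho\le\tau\le R/8}G_\tau+F_{R/4}$, where $\tau$ runs over powers of $2$. For $x\in B_M$, Lemma 5.1 with $E=C\varepsilon\tau^{1+\beta}$ gives
$$
|G_\tau(x)-G_\tau(0)|\le C_M\,\varepsilon\,\tau^{\beta-sp}.
$$
For the last term, use (2.3), the mean value theorem for the kernel, and (4.2):
$$
|F_{R/4}(x)-F_{R/4}(0)|\le C|u(x)|^{p-1}R^{-sp}+CM\int_{|y|>R/16}\frac{|u|^{p-1}}{|y|^{N+sp+1}}\,dy\le C_M\,\varepsilon R^{\beta-sp}.
$$
Summing proves (5.2).

*Step 2: energy bounds.* Put
$$
\mathcal A(x,y)=\frac{J(\delta u)-J(\delta\ell)}{\delta u-\delta\ell},
$$
with $\mathcal A=J'(\delta\ell)$ where $\delta u=\delta \ell$. This function is symmetric. By (2.2),
$$
c|x-y|^{p-2}\le\mathcal A(x,y)\le C|x_1-y_1|^{p-2}\qquad\text{a.e. on }B_R\times B_R.\tag{5.3}
$$
Let $\mathcal E_\rho(f,g)=\iint\mathcal A\,\delta f\,\delta g\,\zeta_\rho(x-y)\,d\mu$.

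Let $\varphi$ be Lipschitz and supported in $B_\rho$. Then $\iint J(\delta\ell)\,\delta\varphi\,\zeta_\rho(x-y)\,d\mu=0$, as one sees by integrating in $x$ with $x-y$ fixed. So (5.1) becomes
$$
\mathcal E_\rho(\omega,\varphi)=-2\int f_\rho\,\varphi\,dx .\tag{5.4}
$$
Only points of $B_{2\rho}$ enter the left side.

Take $\eta=\zeta_\rho$ and
$$
I=\iint\mathcal A\,|\delta\omega|^2\big(\eta(x)^2+\eta(y)^2\big)\zeta_\rho(x-y)\,d\mu .
$$
This is finite by (5.3) and (2.1), because $\omega$ is Lipschitz in $B_R$. The same bounds and Cauchy–Schwarz give
$$
\iint\mathcal A\,|\delta\omega|\,|\delta(\eta^2)|\,\zeta_\rho(x-y)\,d\mu\le C_\rho\sqrt I .
$$
Test (5.4) with $\eta^2$ and with $\eta^2\omega$. Using (2.5), and (5.2) with $M=\rho$, we get
$$
|f_\rho(0)|\le C_\rho(1+\sqrt I),\qquad I\le C_\rho\big(1+\sqrt I+|f_\rho(0)|\big).
$$
Consequently, for each $\rho$ and all large $j$,
$$
\iint_{B_{\rho/4}\times B_{\rho/4}}\mathcal A\,|\delta\omega|^2d\mu+\mathcal D_{B_{\rho/4}}(\omega)+\sup_{B_\rho}|f_\rho|\le C_\rho.\tag{5.5}
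$$
By (2.6) and the compact embedding of $W^{s_0/2,2}$ in $L^2$ on balls [8], a subsequence of $\omega_j$ converges in $L^2_{\rm loc}(\mathbb R^N)$. Its limit satisfies $|\omega_\infty|\le4(1+|x|)^{1+\beta}$.

*Step 3: the limit is affine.* Fix $\varphi\in C_c^\infty(B_M)$ with mean zero, and fix $\rho\ge M$. By (5.4) and (5.2),
$$
|\mathcal E_\rho(\omega_j,\varphi)|\le C_\varphi\,\rho^{\beta-s_0p}.\tag{5.6}
$$
We claim that, as $j\to\infty$,
$$
\mathcal E_\rho(\omega_j,\varphi)-(p-1)|a_j|^{p-2}\int\omega_j\,L_{s_j,\rho}\varphi\,dx\to0.\tag{5.7}
$$
Split both terms according to whether the increment $z=x-y$ lies in the cone $\Gamma=\{|z_1|\le\nu|z|\}$. In this argument constants may depend on $\rho$ and $\varphi$.

The contribution of $\Gamma$ to the first term is at most $C\nu^{(p-1)/2}$. This follows from Cauchy–Schwarz, (5.5) with $8\rho$ in place of $\rho$, (5.3) and (2.1). The contribution of $\Gamma$ to the second term is at most $C\nu^{p-1}$, by (2.1).

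For each $z$ we have
$$
\int\delta\omega(x,x-z)\,\delta\varphi(x,x-z)\,dx=\int\omega(x)\big(2\varphi(x)-\varphi(x+z)-\varphi(x-z)\big)dx .
$$
So the remaining part of the difference in (5.7) is
$$
\iint_{x-y\notin\Gamma}\Big[\frac{J(\delta\ell+\varepsilon\,\delta\omega)-J(\delta\ell)}\varepsilon-(p-1)|\delta\ell|^{p-2}\delta\omega\Big]\delta\varphi\;\zeta_\rho(x-y)\,d\mu .
$$
By (2.4) and $|\delta\varphi|\le C|x-y|$, this is bounded by $C\varepsilon\nu^{p-3}\mathcal D_{B_{2\rho}}(\omega)\le C\varepsilon\nu^{p-3}$. Letting $j\to\infty$ and then $\nu\to0$ proves (5.7).

From (5.6) and (5.7),
$$
\Big|\int\omega_\infty\,L_{s_\infty,\rho}\varphi\,dx\Big|\le C_\varphi\,\rho^{\beta-s_0p},
$$
with $C_\varphi$ independent of $\rho$. By Lemma 5.2, $\omega_\infty$ is affine.

*Step 4: uniform convergence.* Let $\Lambda$ bound $|\omega_j-\omega_\infty|$ on $B_{32}$ for all large $j$. Put
$$
\psi=\omega_\infty+\Lambda(|x|-1)_+,\qquad W=\omega_j-\psi .
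$$
Then $\psi$ is Lipschitz and independent of $j$, and $W\le0$ on $B_{32}\setminus B_2$.

For $l>0$, the function $\varphi=(W-l)_+\mathbf 1_{B_2}$ is Lipschitz with compact support in $B_2$. Let $A_l=\{\varphi>0\}$. By (5.3)–(5.5), (2.1) and Cauchy–Schwarz,
$$
\mathcal E_{16}(\varphi,\varphi)\le\mathcal E_{16}(W,\varphi)=-2\int f_{16}\,\varphi\,dx-\mathcal E_{16}(\psi,\varphi)\le C|A_l|+C|A_l|^{1/2}\mathcal E_{16}(\varphi,\varphi)^{1/2},
$$
with $C$ independent of $j$ and $l$. Thus $\mathcal D_{B_4}(\varphi)\le C|A_l|$, and (2.8) gives $\int\varphi\le C|A_l|^{1+\kappa}$.

By Lemma 2.3(i), for every $l_0>0$,
$$
\sup_{B_1}(\omega_j-\omega_\infty)\le l_0+C\,|\{\omega_j-\omega_\infty>l_0\}\cap B_2|^\kappa .
$$
The last term tends to zero as $j\to\infty$. The same argument applies to $-\omega_j$, which satisfies (5.4) with $-f_\rho$. So $\omega_j\to\omega_\infty$ uniformly in $B_1$. Finally, $\omega_j(0)=0$ gives $\omega_\infty(0)=0$. ∎

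**Proposition 5.4.** *There is $\epsilon=\epsilon(N,p,s_0,\beta)>0$ with the following property. If $u\in\mathcal S_s$ and $|u(x)-e\cdot x|\le\epsilon$ in $B_1$ for some unit vector $e$, then there is $a\in\mathbb R^N$ with $|a|\le1$ and*
$$
|u(x)-a\cdot x|\le4|x|^{1+\beta}\qquad\text{in }B_1 .
$$

*Proof.* Let $c_0=(1-2^{-\beta})/6$. Call $(a^0,\dots,a^n)$ a *chain* for $u$ if $|a^0|=1$ and
$$
|u(x)-a^i\cdot x|\le c_02^{-i(1+\beta)}\quad\text{in }B_{2^{-i}},\qquad0\le i\le n .
$$
In a chain, $|a^{i+1}-a^i|\le3c_02^{-i\beta}$. Hence $|a^n-a^i|\le\frac122^{-i\beta}$. It follows that $\frac12\le|a^n|\le\frac32$ and
$$
|u(x)-a^n\cdot x|\le2^{-i(1+\beta)}\quad\text{in }B_{2^{-i}},\qquad0\le i\le n.\tag{5.8}
$$

We claim that there is $n_0=n_0(N,p,s_0,\beta)$ such that every chain with $n\ge n_0$ can be extended by one term. Otherwise there are $s_j\in[s_0,1)$ and $\bar u_j\in\mathcal S_{s_j}$ with chains that cannot be extended and whose final indices $n_j$ tend to infinity. Let $a_j$ be the last term of the $j$-th chain. Put
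$$
R_j=2^{n_j},\qquad \omega_j=R_j^\beta\big(S_{1/R_j}\bar u_j-a_j\cdot x\big).
$$
By (5.8), Lemma 5.3 applies. So for some $b\in\mathbb R^N$ and some large $j$, we have $|\omega_j-b\cdot x|\le c_02^{-1-\beta}$ in $B_1$. Then $a_j+R_j^{-\beta}b$ extends the $j$-th chain, a contradiction.

Take $\epsilon=c_02^{-n_0(1+\beta)}$. Then $a^0=\dots=a^{n_0}=e$ is a chain, and it extends indefinitely. Let $a=\lim a^n$. The estimate follows from (5.8), and $|a|\le1$ because $u$ is $1$-Lipschitz. ∎

## 6. Proof of Theorem 1

Take $\beta=s_0/2$, then $\epsilon$ from Proposition 5.4, and then $\lambda,\theta$ from Proposition 4.2. Choose $\alpha\in(0,\beta]$ with $1-\theta\le\lambda^\alpha$. We claim that every $u\in\mathcal S_s$ is differentiable at $0$ and satisfies
$$
|u(x)-\nabla u(0)\cdot x|\le C|x|^{1+\alpha}\qquad\text{in }B_1.\tag{6.1}
$$

Let $u^{(m)}=(1-\theta)^{-m}S_{\lambda^m}u$. Whenever $u^{(m)}\in\mathcal S_s$, we have
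$$
|u(x)|\le(1-\theta)^m|x|\le\lambda^{-\alpha}|x|^{1+\alpha}\qquad\text{for }\lambda^{m+1}\le|x|<\lambda^m.\tag{6.2}
$$
If $u^{(m)}\in\mathcal S_s$ for all $m$, then (6.1) holds with $\nabla u(0)=0$.

Otherwise let $n$ be the first index with $u^{(n+1)}\notin\mathcal S_s$. Then $u^{(n)}$ satisfies alternative (B). Apply Proposition 5.4 to $S_{2\lambda}u^{(n)}\in\mathcal S_s$, and use the Lipschitz bound on $B_1\setminus B_{2\lambda}$. This gives $a$ with $|a|\le1$ and
$$
|u^{(n)}(x)-a\cdot x|\le C|x|^{1+\alpha}\qquad\text{in }B_1 .
$$
Scaling back, for $|x|<\lambda^n$,
$$
|u(x)-(1-\theta)^na\cdot x|\le C(1-\theta)^n\lambda^{-n\alpha}|x|^{1+\alpha}\le C|x|^{1+\alpha}.
$$
For $\lambda^n\le|x|<1$ the same bound follows from (6.2), since $(1-\theta)^n|a|\le(1-\theta)^m$ for $m<n$. This proves (6.1).

Now let $u$ be as in Theorem 1. Normalize so that $x_0=0$, $R=1$ and $\mathfrak T(u;0,4)=1$. By Proposition 3.2, there is $C_1=C_1(N,p,s_0)$ such that $(u(z+\cdot)-u(z))/C_1\in\mathcal S_s$ for all $z\in B_1$. Hence $|\nabla u(z)|\le C_1$ and
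$$
|u(x)-u(z)-\nabla u(z)\cdot(x-z)|\le C|x-z|^{1+\alpha}\qquad(z\in B_1,\ |x-z|<1).
$$
Let $z,z'\in B_1$ with $d=|z-z'|<\frac12$. Comparing the two expansions on $B_d(z)$ gives $|\nabla u(z)-\nabla u(z')|\le Cd^\alpha$. For $d\ge\frac12$ this follows from the gradient bound. ∎

## 7. Proof of Theorem 3

In this section $s_0=s$.

**Part (a).** Let $\epsilon$ be given by Proposition 5.4 for the exponent $\beta$, and let $\nabla u(x_0)\ne0$. By Theorem 1, $\nabla u$ is continuous. After multiplying $u$ by a constant, there are a unit vector $e$ and a ball $B_{2r_0}(x_0)\Subset\Omega$ in which $|\nabla u|\le1$ and $|\nabla u-e|\le\epsilon$.

For $z\in B_{r_0}(x_0)$ and $r\le r_0$ put $u_{z,r}=(u(z+r\,\cdot)-u(z))/r$. The tails $T(u_{z,r_0})$ are bounded uniformly in $z$. By (4.1) there is $r$, independent of $z$, with $u_{z,r}\in\mathcal S_s$. Proposition 5.4 applies to each $u_{z,r}$. It gives uniform expansions of order $1+\beta$ at all points $z\in B_{r_0}(x_0)$. As in Section 6, $u\in C^{1,\beta}(B_{r_0}(x_0))$. ∎

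Part (b) rests on the following obstruction.

**Lemma 7.1.** *Let $sp<\gamma<1$. Suppose $u$ is $(s,p)$-harmonic and of class $C^{1,\gamma}$ near $x_0$, with $\nabla u(x_0)\ne0$. Then the set $\{y\in\mathbb R^N:u(y)=u(x_0)\}$ has measure zero.*

*Proof.* Normalize so that $x_0=0$, $u(0)=0$ and $a=\nabla u(0)$ is a unit vector. Choose $\rho_0$ such that, in $B_{4\rho_0}$, $u$ is $(s,p)$-harmonic and $C^{1,\gamma}$ with $\frac12\le|\nabla u|\le2$. Constants may now depend on $u$ and $\gamma$.

Let $|x|<\rho_0$ and $\tau\le\rho_0$. Subtract the tangent plane at $x$, as in the proof of Lemma 5.1, and use (2.3):
$$
|G_\tau(x)|\le C\int|\nabla u(x)\cdot z|^{p-2}|z|^{1+\gamma}|h_\tau(z)|\,dz\le C\tau^{p-1+\gamma-sp}.\tag{7.1}
$$
We deduce that
$$
|G_\tau(x)-G_\tau(0)|\le C|x|^{p-1}\tau^{\gamma-sp}.\tag{7.2}
$$
For $\tau\le|x|$ this follows from (7.1). For $\tau>|x|$ it follows from Lemma 5.1, with $E=C\tau^{1+\gamma}$ and $|u(x)-a\cdot x|\le C|x|^{1+\gamma}$.

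By (5.1) and dominated convergence, $F_\tau\to0$ in distributions on $B_{\rho_0}$ as $\tau\to0$. Hence, for $\rho\le\rho_0$,
$$
F_\rho=-\sum_{i\ge1}G_{2^{-i}\rho}\qquad\text{in }B_{\rho_0}.
$$
The series converges uniformly by (7.1), and all the functions are continuous, so the identity holds pointwise. By (7.2),
$$
|F_\rho(x)-F_\rho(0)|\le C|x|^{p-1}\rho^{\gamma-sp},\tag{7.3}
$$
with $C$ independent of $\rho$.

Now take $x=ta$ with $t\downarrow0$, so that $u(x)=t+o(t)>0$. Write $\tilde k=(1-\zeta_\rho)k\ge0$. Since $J$ is increasing,
$$
\begin{aligned}
F_\rho(x)-F_\rho(0)&\ge\int\big[J(u(x)-u(y))-J(-u(y))\big]\tilde k(x-y)\,dy-C_\rho t\\
&\ge u(x)^{p-1}\int_{\{u=0\}}\tilde k(x-y)\,dy-C_\rho t .
\end{aligned}
$$
Divide by $t^{p-1}$ and let $t\to0$. Since $p<2$, (7.3) gives
$$
\int_{\{u=0\}\setminus B_\rho}k(y)\,dy\le C\rho^{\gamma-sp}.
$$
Letting $\rho\to0$ proves the lemma. ∎

**Part (b).** Let $(q_m)_{m\ge2}$ enumerate $\mathbb Q\cap(0,1]$. Define $g=0$ in $B_2$, and $g(y)=q_m\operatorname{sgn}y_1$ for $m\le|y|<m+1$. Minimize
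$$
\iint_{(\mathbb R^N\times\mathbb R^N)\setminus(B_1^c\times B_1^c)}|\delta u|^p\,d\mu
$$
among functions equal to $g$ outside $B_1$. The functional is finite at $g$, coercive and strictly convex, so there is a unique minimizer $u$. It is $(s,p)$-harmonic in $B_1$. By truncation $|u|\le1$, and by uniqueness $u$ is odd in $x_1$.

If $u$ were constant in $B_1$, then $u=g$. The equation would give $\int J(g(y))k(x-y)\,dy=0$ for $x\in B_1$. But reflection in $\{y_1=0\}$ shows that this integral is positive when $x_1>0$. So $u$ is nonconstant in $B_1$.

By Theorem 1, $u\in C^1(B_1)$. Let $V$ be a nonempty open subset of $B_1\cap\{\nabla u\ne0\}$. Then $u(V)$ contains an interval, so $u(x_0)=\pm q_m$ for some $x_0\in V$ and some $m$. This value is taken on a half-annulus, which has positive measure. By Lemma 7.1, $u\notin C^{1,\gamma}(V)$ for any $\gamma>sp$. ∎
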